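\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\textup{(\theenumi)}}

\newcommand{\K}{\mathcal{K}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Inv}{\operatorname{Inv}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\coker}{\operatorname{coker}}

\title{Relative Morita equivalence of $C^*$-algebras\\ of arbitrary countable graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
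\maketitle

\begin{abstract}
We classify the pairs $(C^*(E),\D(E))$ of graph $C^*$-algebras and their diagonals up to relative Morita equivalence, for all countable directed graphs $E$. The complete invariant consists of the monoid of projections, the type and index map of each strongly connected component, and a sign for each component with finitely many edges. Components with infinitely many edges carry no sign. In particular $\mathcal{O}_\infty$ and $\mathcal{O}_{\infty,-}$ are isomorphic together with their diagonals, which answers a question of Eilers and Ruiz and disproves one of their conjectures. As an application, we classify all graph $C^*$-algebras of real rank zero up to stable isomorphism.
\end{abstract}

\noindent{\bf Contents}

\medskip

1. Introduction

2. The invariant of a graph pair

3. Invariance under relative Morita equivalence

4. Moves on rows

5. Reservoirs

6. Matching rows

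7. Classification of graph pairs

8. Graph pairs with infinite components

9. Graph $C^*$-algebras of real rank zero

\section{Introduction}
Let $E$ be a countable directed graph. Its $C^*$-algebra $C^*(E)$ is generated by projections $p_v$ and partial isometries $s_e$ with $s_e^*s_e=p_{r(e)}$, subject to the Cuntz--Krieger relations (see \cite{Rae}). The projections $s_\alpha s_\alpha^*$ of finite paths $\alpha$ generate the diagonal $\D(E)$. We call $(C^*(E),\D(E))$ the \emph{graph pair} of $E$, and write $G_E$ for the graph groupoid. Let $\K$ be the compact operators on $\ell^2(\N)$, $\C\subset\K$ the diagonal operators, and $\R$ the groupoid $\N\times\N$.

K. Matsumoto \cite{Ma} introduced relative Morita equivalence of pairs of $C^*$-algebras and characterized it as isomorphism after tensoring with $(\K,\C)$. For Cuntz--Krieger pairs of irreducible non-permutation finite matrices he identified it with flow equivalence, using the theorem of Matsumoto--Matui \cite{MM}. By Franks \cite{Fr}, the group $\coker(I-A)$ and the number $\det(I-A)$ then form a complete invariant. Carlsen--Eilers--Ortega--Restorff \cite{CEOR} extended the relation with flow equivalence to reducible finite matrices, whose flow equivalence was classified by Boyle and Huang \cite{Bo,BH}.

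Much less has been known for infinite graphs. The AF case goes back to Krieger \cite{Kr}, and the work of S{\o}rensen \cite{So} covers simple unital graph algebras after stabilization. For graphs with finitely many vertices, Eilers--Ruiz \cite{ER1} conjectured that isomorphism of graph pairs is generated by certain moves, and confirmed this for several classes (see also \cite{AER}). In \cite{ER2} they isolated the following open question. Let $\mathcal{O}_{\infty,-}$ be the algebra obtained from the usual graph of $\mathcal{O}_\infty$ by a Cuntz splice and the addition of a source. The two algebras are isomorphic. Is there an isomorphism preserving the diagonals?

In this paper we will classify graph pairs with no hypothesis on the graph. A \emph{component} of $E$ is a maximal strongly connected subgraph containing a cycle. Its \emph{type} is \emph{cyclic} if it is a single cycle, \emph{infinite} if it has infinitely many edges, and \emph{finite noncyclic} otherwise. The invariant $\Inv(E)$ consists of the Murray--von Neumann monoid of $C^*(E)$ and, for each component $K$, the $K_1$-group of the corresponding subquotient together with its index map. An isomorphism $(\mu,\nu)$ of invariants is \emph{oriented} if it preserves the types and a sign attached to each finite component. This sign is that of $\det(I-A_K)$ when the determinant is nonzero. The precise definition is Definition \ref{def:inv}.

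\begin{theorem}[Theorem \ref{thm:main}]
For countable graphs $E$ and $F$, the following assertions are equivalent:
\begin{enumerate}
\item $(C^*(E),\D(E))$ and $(C^*(F),\D(F))$ are relatively Morita equivalent.
\item $(C^*(E)\otimes\K,\D(E)\otimes\C)\cong(C^*(F)\otimes\K,\D(F)\otimes\C)$.
\item $G_E\times\R\cong G_F\times\R$.
\item There is an oriented isomorphism $(\mu,\nu)\colon\Inv(E)\to\Inv(F)$.
\end{enumerate}
If $E$ and $F$ have finitely many vertices, their graph pairs are isomorphic if and only if \textup{(4)} holds with $\mu[1]=[1]$.
\end{theorem}

The equivalence of (1), (2) and (3) is known \cite{Ma,CRS}; the new assertion is (4). It shows that the determinant obstruction occurs only at finite components.

\begin{theorem}[Theorems \ref{thm:rigid} and \ref{thm:simple}]
Suppose that all components of $E$ and $F$ are infinite. Then their graph pairs are relatively Morita equivalent if and only if $C^*(E)\otimes\K\cong C^*(F)\otimes\K$. If moreover both algebras are unital, or both are purely infinite simple, then the graph pairs are isomorphic if and only if $C^*(E)\cong C^*(F)$.
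\end{theorem}

Thus the question of Eilers--Ruiz has a positive answer, and their conjecture is false (Corollary \ref{cor:ER}). We will finally remove the diagonal.

\begin{theorem}[Theorem \ref{thm:rr0}]
Let $E$ and $F$ be countable graphs satisfying Condition \textup{(K)}. Then $C^*(E)\otimes\K\cong C^*(F)\otimes\K$ if and only if $\Inv(E)\cong\Inv(F)$.
\end{theorem}

These are the graph algebras of real rank zero. The theorem confirms the conjecture of Eilers--Restorff--Ruiz \cite{ERR} that ordered filtered $K$-theory classifies graph algebras with finitely many ideals (Corollary \ref{cor:ERR}). Earlier classification results cover the unital case \cite{ERRS2}, the case of one ideal \cite{ET}, and, with a different invariant, the purely infinite case with finitely many ideals \cite{BM}. The unoriented invariant is a version of the reduced filtered $K$-theory of \cite{Re,ABK}.

Our main tool is row operations on $I-A$ which keep $A$ nonnegative, an idea due to Franks \cite{Fr} and developed in \cite{Bo,ERRS2,AER}. The new point is to use infinitely many of them, alternately on the two graphs, so that each row is changed only finitely often. In an infinite component there is always a spare row to absorb a determinant.

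\section{The invariant of a graph pair}\label{sec:inv}
A matrix $A=[A(v,w)]_{v,w\in V}$ over $\Z_+$, with $V$ countable, is \emph{admissible} if each row $A_v$ is nonzero and finitely supported. We identify $A$ with the graph having $A(v,w)$ edges from $v$ to $w$. To a countable graph $E$ we assign the matrix $A$ of a desingularization \cite{DT}. Then $G_E$ is the reduction of $G_A$ to the full clopen set of paths starting in $E^0$, and the pair of $E$ is the corresponding corner of the pair of $A$. Components of $E$ and of $A$ correspond, with the same types.

We write $\Z^V$ for the finitely supported row vectors, with basis $V$, and put $\partial=\partial_A=A-I$. Inequalities between vectors are entrywise. We regard a vector $x\ge0$ as a finite collection of tokens. If $x\ge w$, then \emph{firing} $w$ replaces $x$ by $x+w\partial=x-w+A_w$. The inverse operation is \emph{unfiring}. A \emph{route} is a finite sequence of such operations, and it is \emph{forward} if it has no unfiring. It \emph{uses} the vertices that it fires or unfires. Its \emph{chain} $c\in\Z^V$ counts the operations with signs, so that the route leads from $x$ to $x+c\partial$. A route remains valid if further tokens are added.

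Write $x\equiv y$ if there is a route from $x$ to $y$. The graph monoid is $M_A=\Z_+^V/{\equiv}$. A set $H\subset V$ is \emph{hereditary} if no edge leaves it, and \emph{saturated} if $\supp A_v\subset H$ implies $v\in H$. Let $H(x)$ be the smallest saturated hereditary set containing $\supp x$. We use the following results of Ara--Moreno--Pardo \cite{AMP}.
\begin{itemize}
\item[(M1)] If $x\equiv y$, there are forward routes from $x$ and from $y$ to a common vector.
\item[(M2)] Saturated hereditary sets $H$ correspond bijectively to the order ideals $M_H=\{[x]\mid x\in\Z_+^H\}$. In particular, $w\in H(x)$ if and only if $[w]\le n[x]$ for some $n$.
\item[(M3)] If $a+c=b+c$ in $M_A$, with $c\le na$ and $c\le nb$ for some $n$, then $a=b$.
\item[(M4)] $M_A$ is the Murray--von Neumann monoid of $C^*(A)$, with $[v]=[p_v]$.
\end{itemize}
A route starting in $\Z_+^H$ uses only vertices of $H$. Hence $k_0(H):=\Z^H/\Z^H\partial$ is the Grothendieck group of $M_H$, and (M3) gives
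\begin{equation}\label{eq:sep}
x\equiv y\iff H(x)=H(y)\ \text{ and }\ x-y\in\Z^{H(x)}\partial .
\end{equation}
A vertex is \emph{reachable from} $x$ if it ends a path of length $\ge0$ starting in $\supp x$. By K\"onig's lemma,
\begin{equation}\label{eq:konig}
w\in H(x)\iff\text{every infinite path from $w$ meets a vertex reachable from $x$.}
\end{equation}
For the same reason, if no infinite path from $\supp x$ stays in a set $W$, we can fire the tokens of $x$ in $W$, and their descendants in $W$, until none is left there.

Two vertices $v,w$ lie in the same \emph{class} if $H(v)=H(w)$. For a class $\gamma\ni v$, put $H_\gamma=H(v)$ and $H_\gamma^-=H_\gamma\setminus\gamma$. These notions depend only on $\equiv$. A path between two vertices of $\gamma$ stays in $\gamma$.

\begin{lemma}\label{lem:core}
Suppose that a class $\gamma$ contains a cycle. Then it contains exactly one component $K$, which we call its \emph{core}. Every vertex of $\gamma$ leads to $K$, every infinite path in $\gamma$ enters $K$, and every edge leaving $K$ ends in $H_\gamma^-$. The set $H_\gamma^-$ is the largest proper saturated hereditary subset of $H_\gamma$, and it is generated by the ends of the edges leaving $K$.
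\end{lemma}
\begin{proof}
By \eqref{eq:konig}, every cycle in $\gamma$ is reachable from every vertex of $\gamma$. So these cycles lie in one component $K$, and a vertex of $\gamma$ reachable from $K$ belongs to $K$. Again by \eqref{eq:konig}, an infinite path in $H_\gamma$ meets a vertex reachable from $K$. This gives the assertions on infinite paths and on generators. The set $H_\gamma^-$ is hereditary, and it is saturated because each vertex of $\gamma$ emits an edge into $\gamma$. A saturated hereditary set meeting $\gamma$ contains $H_\gamma$.
\end{proof}

We also write $H_K,H_K^-$ for $H_\gamma,H_\gamma^-$, and $A_W$ for the restriction of $A$ to a subset $W\subset V$. A set $Q\subset\gamma$ is \emph{closed} if it contains $K$ and no edge goes from $Q$ to $\gamma\setminus Q$. Then $A_\gamma$ is locally nilpotent on $\Z^\gamma/\Z^Q$, so $I-A_\gamma$ and $I-A_Q$ have the same kernel and cokernel. If $K$ is finite, every finite subset of $\gamma$ lies in a finite closed set. Put
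\[
k_1(K)=\ker(I-A_K),\qquad k_0(K)=\coker(I-A_K)=\coker\bigl(k_0(H_K^-)\to k_0(H_K)\bigr),
\]
and define the \emph{index map} $\delta_K\colon k_1(K)\to k_0(H_K^-)$ by $\delta_K(d)=[d\partial]$.

We next define signs. Let $D$ be an endomorphism of a finite-dimensional real vector space, and let $\lambda\colon\ker D\to\coker D$ be an isomorphism. Take an endomorphism $\tilde\lambda$ whose restriction to $\ker D$ lifts $\lambda$, and put $r=\dim\ker D$. Then $\det(D+s\tilde\lambda)=ds^r+O(s^{r+1})$, where $d\ne0$ depends only on $D$ and $\lambda$. Put $\varepsilon(D,\lambda)=\sgn d$. The following rules come directly from the definition.
\begin{itemize}
\item[(S1)] Composing $D$ on either side with an invertible $N$, and transporting $\lambda$ accordingly, multiplies $\varepsilon$ by $\sgn\det N$.
\item[(S2)] If $D$ is block triangular with diagonal blocks $D_1$ and an invertible $D_2$, then $D$ and $D_1$ have canonically the same kernel and cokernel, and $\varepsilon(D,\lambda)=\sgn(\det D_2)\,\varepsilon(D_1,\lambda)$.
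\end{itemize}
For a finite component put $\varepsilon_K(\lambda)=\varepsilon(I-A_K,\lambda)$. By (S2), any finite closed set may be used in place of $K$.

\begin{definition}\label{def:inv}
The invariant $\Inv(A)$ consists of $M_A$ and the maps $\delta_K$. An \emph{isomorphism} $(\mu,\nu)\colon\Inv(A)\to\Inv(B)$ consists of
\begin{enumerate}
\item a monoid isomorphism $\mu\colon M_A\to M_B$ for which $\mu(H_K)=H_{K'}$ defines a bijection $K\mapsto K'$ between the components, and
\item group isomorphisms $\nu_K\colon k_1(K)\to k_1(K')$ with $\delta_{K'}\circ\nu_K=\mu\circ\delta_K$.
\end{enumerate}
Here $\mu$ also denotes the induced maps on saturated hereditary sets and on the groups $k_0$. The isomorphism is \emph{oriented} if $K$ and $K'$ always have the same type and, for every finite $K$,
\[
\varepsilon_{K'}(\mu\circ\lambda\circ\nu_K^{-1})=\varepsilon_K(\lambda)
\]
for one, equivalently every, isomorphism $\lambda\colon k_1(K)\otimes\mathbb{R}\to k_0(K)\otimes\mathbb{R}$. For a countable graph $E$ we put $\Inv(E)=\Inv(A)$, where $A$ is a desingularization.
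\end{definition}

If $k_1(K)=0$, the sign condition compares the signs of $\det(I-A_K)$ and $\det(I-B_{K'})$. If $K$ is cyclic, it says that $\nu_K$ maps $\sum_{v\in K}v$ to $\sum_{v\in K'}v$. The next section shows that the choice of desingularization does not matter.

\section{Invariance under relative Morita equivalence}
Let $X_A$ be the infinite path space of $A$, with shift $\sigma$ and cylinder sets $Z(\alpha)$. The groupoid $G_A$ consists of the triples $(x,k-l,y)$ with $\sigma^kx=\sigma^ly$. The following proof uses the transfer operators from Matui's homology computation \cite{Matui}, and refines the argument of \cite{MM} with attracting periodic points and zeta functions.

\begin{proposition}\label{prop:nec}
If $G_A\times\R\cong G_B\times\R$, there is an oriented isomorphism $\Inv(A)\to\Inv(B)$.
\end{proposition}
\begin{proof}
Attaching an infinite head to each vertex replaces $G_A$ by $G_A\times\R$ \cite[Lemma 4.1]{CRS}, and does not change the invariant. So we may assume given an isomorphism $\varphi\colon G_A\to G_B$. Let $h\colon X_A\to X_B$ be its restriction.

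\emph{Step 1: the monoid.}
There is an additive surjection $\rho_A\colon C_c(X_A,\Z_+)\to M_A$ with $\rho_A(1_{Z(\alpha)})=[r(\alpha)]$, because subdividing a cylinder amounts to a firing. It takes the same value on the source and range of a compact open bisection. Hence $\mu(\rho_A(\xi))=\rho_B(\xi\circ h^{-1})$ defines an isomorphism $\mu$. The set $X_H$ of paths that eventually lie in $H$ is the union of the compact open sets with class in $M_H$. Therefore $h(X_H)=X_{\mu H}$.

Let $x$ be a periodic point in a component $K$. Then $H_K$ is the smallest $H$ with $x\in X_H$. The point $h(x)$ has nontrivial isotropy, so it is eventually periodic in some component $K'$, and $\mu(H_K)=H_{K'}$. This gives the bijection of components. The set $Y_K=X_{H_K}\setminus X_{H_K^-}$ consists of the paths that eventually lie in $K$, and $h(Y_K)=Y_{K'}$.

\emph{Step 2: an isomorphism of complexes.}
Put $\Lambda=\Z[\tau,\tau^{-1}]$. Let $\kappa$ be a continuous $\Z$-valued homomorphism on a graph groupoid, and let $1_x$ denote the point mass at $x$. Define
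\[
(L_\kappa\xi)(y)=\sum_{\sigma x=y}\tau^{\kappa(x,1,y)}\xi(x).
\]
For $g=(x,k-l,y)$ with $\sigma^kx=\sigma^ly$, put
\[
\langle g\rangle=\sum_{0\le i<k}\tau^{\kappa(x,i,\sigma^ix)}1_{\sigma^ix}
-\tau^{\kappa(g)}\sum_{0\le j<l}\tau^{\kappa(y,j,\sigma^jy)}1_{\sigma^jy}.
\]
This does not depend on the choice of $k,l$, and
\[
\langle gg'\rangle=\langle g\rangle+\tau^{\kappa(g)}\langle g'\rangle,\qquad
(I-L_\kappa)\langle g\rangle=1_x-\tau^{\kappa(g)}1_y .
\]
We use $\kappa'(x,n,y)=n$ on $G_B$ and $\kappa=\kappa'\circ\varphi$ on $G_A$. Define
\[
\Phi_0\xi=\xi\circ h^{-1},\qquad \Phi_1\xi=\sum_x\xi(x)\langle\varphi(x,1,\sigma x)\rangle .
\]
Locally in $x$, the element $\langle\varphi(x,1,\sigma x)\rangle$ is a fixed combination of point masses $1_{h_i(x)}$, where the $h_i$ are local homeomorphisms. So both formulas define maps $C_c(X_A,\Lambda)\to C_c(X_B,\Lambda)$, and identities between such maps can be checked on point masses. We obtain $(I-L_{\kappa'})\Phi_1=\Phi_0(I-L_\kappa)$. The elements $(x,1,\sigma x)$ generate $G_A$, so $\Phi_1\langle g\rangle=\langle\varphi(g)\rangle$. Hence the same construction for $\varphi^{-1}$ gives the inverse of $\Phi_1$. These maps respect orbits, so they restrict to the sets $X_H$ and $Y_K$.

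\emph{Step 3: index maps and types.}
Put $\tau=1$ and $L=L_\kappa$. The map $v\mapsto1_{Z(v)}$ embeds $\Z^H$ in $C_c(X_H,\Z)$ and $\Z^K$ in $C_c(Y_K,\Z)$. The operator $L$ acts as $A$, respectively $A_K$, on these subgroups, and is locally nilpotent on the quotients. So the inclusions identify the kernels and cokernels of $L-I$ with those of Section \ref{sec:inv}. The map $\delta_K$ is the connecting map of the sequence
\[
0\to C_c(X_{H_K^-},\Z)\to C_c(X_{H_K},\Z)\to C_c(Y_K,\Z)\to0 .
\]
Since $\Phi_0$ induces $\mu$, the map $\Phi_1$ induces the required $\nu_K$.

A component $K$ is cyclic exactly when $Y_K$ has only one orbit with nontrivial isotropy. Suppose that $K$ is finite, so that its path space $X_K$ is compact. Let $x\in X_K$ have least period $p$. Then $\Phi_1\langle(x,p,x)\rangle=\langle\varphi(x,p,x)\rangle$ is, up to sign, the sum of the point masses on the corresponding periodic orbit in $K'$. Its support lies in a compact set independent of $x$. All periodic orbits of $K'$ arise in this way, so $K'$ is finite. By symmetry, types are preserved.

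\emph{Step 4: signs.}
If $K$ is a cycle without exits, then $\delta_K=0$, and we replace $\nu_K$ by $-\nu_K$ if necessary. Let $K$ be any other finite component. Its periodic points are not isolated in $X_A$. Consider an isotropy element $(y,n,y)$, $n\ne0$, at a non-isolated point. Its local homeomorphism maps arbitrarily small neighbourhoods of $y$ into themselves if and only if $n>0$. This property is preserved by $\varphi$. Hence $\kappa(x,p,x)>0$ for each periodic $x\in X_K$ and each period $p>0$.

Choose $m\ge1$ such that $\kappa(x,1,\sigma x)$ depends only on the first $m$ edges of $x\in X_K$. Let $P\subset C_c(Y_K,\Lambda)$ be spanned by the cylinders of length $m$ in $X_K$, and put $P'=\Lambda^{K'}$. These are invariant under $L_\kappa$ and $L_{\kappa'}$ respectively, and the operators are locally nilpotent on the quotients. Put $D=(I-L_\kappa)|_P$ and $D'=(I-L_{\kappa'})|_{P'}$. Expanding the determinants over disjoint cycles gives
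\[
\det D,\ \det D'\in1+\tau\Z[\tau].
\]
For large $n$, the maps $f_i=L_{\kappa'}^n\Phi_i$ send $P$ into $P'$. They satisfy $D'f_1=f_0D$ and induce isomorphisms on kernels and cokernels. Therefore
\[
0\longrightarrow P\xrightarrow{\binom{D}{f_1}}P\oplus P'\xrightarrow{(-f_0\ \ D')}P'\longrightarrow0
\]
is exact, and it splits. If $(a\ \ b)$ is a left inverse of the first map, then
\[
N=\begin{bmatrix}a&b\\-f_0&D'\end{bmatrix}\ \text{ is invertible over }\Lambda,\qquad
N\begin{bmatrix}D&0\\f_1&I\end{bmatrix}=\begin{bmatrix}I&b\\0&D'\end{bmatrix}.
\]
So $\det N=\pm\tau^k$ and $\det N\det D=\det D'$, which forces $\det N=1$.

Now put $\tau=1$. The last identity induces $-f_1$ on kernels and $-f_0$ on cokernels. By (S1) and (S2), we have $\varepsilon(D',f_0\lambda f_1^{-1})=\varepsilon(D,\lambda)$. Here $f_0,f_1$ induce $\mu,\nu_K$, and $\varepsilon(D,\cdot)=\varepsilon_K$ by (S2). This is the sign condition.
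\end{proof}

\section{Moves on rows}
\begin{definition}
Suppose that a route with chain $c$ leads from $A_u$ to $y$ and does not use $u$. Replacing the row $A_u$ by $y$ is called a \emph{move at $u$}.
\end{definition}

The new matrix $A'$ is admissible, and $\partial_{A'}=T\partial_A$, where $uT=u+c$ and $vT=v$ for $v\ne u$. The reversed route gives a move back to $A$. Hence a move does not change $\equiv$. By (M1),
\begin{equation}\label{eq:easy}
\text{if $y\equiv u$ and $u$ is not reachable from $A_u+y$, a move replaces $A_u$ by $y$.}
\end{equation}

Every move is composed of \emph{simple moves} and their inverses. A simple move replaces an edge $e$ from $u$ to $w\ne u$ by new edges $[ef]$, one for each edge $f$ starting at $w$. It gives a bijection between the periodic orbits of the two graphs, under which only $w$ can disappear from an orbit. So moves preserve the existence and the type of the core of each class.

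Let $L(A)\subset C^*(A)$ be the $*$-ring generated by the $p_v$ and $s_e$, and let $\Delta(A)$ be the $\Z$-span of the projections $s_\alpha s_\alpha^*$.

\begin{lemma}\label{lem:iso}
A move at $u$ gives an isomorphism $C^*(A')\to C^*(A)$ which maps $L(A')$ onto $L(A)$ and $\Delta(A')$ onto $\Delta(A)$. It fixes every $p_v$, and every $s_g$ for which $g$ does not start at $u$.
\end{lemma}
\begin{proof}
For a simple move, the formulas $s_{[ef]}=s_es_f$ and $s_e=\sum_fs_{[ef]}s_f^*$ preserve the Cuntz--Krieger relations and are inverse to each other. Every path of $A'$ is a path of $A$. Every path of $A$ is either a path of $A'$ or has the form $\alpha e$ with $\alpha$ a path of $A'$. In the second case its range projection is the sum of those of the paths $\alpha[ef]$.
\end{proof}

In the rest of this section, $A$ and $B$ are admissible matrices on the same set $V$ with the same relation $\equiv$. Then $\Z^H\partial_A=\Z^H\partial_B$ for every saturated hereditary $H$, since both are the kernel of the map from $\Z^H$ to the Grothendieck group of $M_H$.

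\begin{definition}
Let $\gamma$ be a class having cores of the same type for $A$ and $B$. A \emph{comparison} for $\gamma$ is an automorphism $U$ of $\Z^\gamma$ with
\[
c\partial_B-cU\partial_A\in\Z^{H_\gamma^-}\partial_A\qquad\text{for all }c\in\Z^\gamma .
\]
If the cores are finite, $U$ is \emph{oriented} if $U$ on $k_1$ and the identity on $k_0$ satisfy the sign condition of Definition \ref{def:inv}.
\end{definition}

A comparison satisfies $I-B_\gamma=U(I-A_\gamma)$. Let $Q$ be finite and closed for both matrices. Since $I-A_\gamma$ and $I-B_\gamma$ are injective on $\Z^\gamma/\Z^Q$, the map $U$ restricts to an automorphism $U_Q$ of $\Z^Q$. By (S1),
\begin{equation}\label{eq:det}
U\text{ is oriented}\iff\det U_Q=1 .
\end{equation}

After a move on $A$ in $\gamma$ with matrix $T$, we always replace $U$ by $UT_\gamma^{-1}$. After such a move on $B$, we replace it by $T_\gamma U$. The result is again a comparison. Moves in other classes do not affect $U$. If the core is finite, a simple move has a finite set $Q$ which is closed before and after it and has $\det T_Q=1$. So an oriented comparison remains oriented.

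\begin{lemma}\label{lem:transient}
Suppose that $A_s=B_s$ for $s\in S$, and that $v\notin S$ lies on no cycle of $A$ or $B$. Then finitely many moves on $A$, at vertices of the class of $v$ outside $S$, make $A_v=B_v$.
\end{lemma}
\begin{proof}
Let $W$ be the set of vertices of $H(v)$ that lead to $v$ in $A$. It lies in the class of $v$. By \eqref{eq:konig}, an infinite path in $W$ would give a cycle through $v$, so there is none. Hence only finitely many $u\in W$ are reachable in $A$ from the vector $B_v$. At each such $u\notin S\cup\{v\}$, make a move by firing the tokens in $W$ until none is left. This does not use $u$, since $W$ contains no cycle. The new edges are old paths.

Suppose that $v$ is still reachable from $B_v$, and take a path ending at its first visit to $v$. Each earlier vertex emits an edge into $W$, and so belongs to $S$. The path is then a path of $B$, and $v$ lies on a cycle of $B$. This is a contradiction. As $v$ is not reachable from $A_v$ either, \eqref{eq:easy} applies.
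\end{proof}

\section{Reservoirs}
In this section $\gamma$ is a class with a noncyclic core. We will show how to carry out row operations in $\gamma$ without losing nonnegativity.

\begin{definition}
A vertex $z\in\gamma$ is a \emph{reservoir} if $z\partial\ge z$. Its \emph{range} is $\Omega=(\gamma\cap\supp z\partial)\cup J$, where $J=H(z\partial|_{H_\gamma^-})\subset H_\gamma^-$.
\end{definition}

\begin{lemma}\label{lem:make}
Let $z$ lie in the core, and let $t\equiv z$ be a source.
\begin{enumerate}
\item After moves at $z$ and $t$, we have $A_z\ge t$, $t\partial\ge z+t$ and $\supp A_z\subset\supp t\partial$.
\item Suppose that these three conditions hold, and let $W\subset H_\gamma$ be finite. Then a move at $z$ makes $z$ a reservoir with $W\subset\supp z\partial$. The new row is supported on vertices reachable from $W\cup\{z\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The core is not a cycle, so there are two distinct first-return paths at $z$. Firing along them is a move which gives $A_z=2z+\xi$ with $\xi\ge0$. By \eqref{eq:easy} we can make $A_t=z$. Unfiring $t$ in the row of $z$ gives $A_z=z+t+\xi$. Firing $z$ twice in the row of $t$ gives $A_t=z+2t+2\xi$.

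(2) By \eqref{eq:konig}, each $w\in W$ has a forward route to a vector $x_w$ supported on vertices reachable from $z$, and this route uses no vertex reachable from $z$. Start from $A_z$ and fire $t$ repeatedly. This produces as many tokens as we wish on $\supp t\partial$. Every vertex reachable from $z$ ends a path from $\supp t\partial$ that does not visit $z$ before its end. So, without using $z$, we can obtain a vector $\ge2z+\sum_wx_w$. Reversing the first routes gives a vector $\ge2z+\sum_{w\in W}w$.
\end{proof}

\begin{lemma}\label{lem:SL}
Let $z$ be a reservoir with range $\Omega$. Let $Q\subset(\Omega\cap\gamma)\setminus\{z\}$ be finite, with $A_q\ge z$ and $q\partial\in\Z^\Omega$ for all $q\in Q$.
\begin{enumerate}
\item For every $c\in\Z^Q$ there is $\pi\in\Z^{\{z\}\cup J}$ such that $(c+\pi)\partial\in\Z^\Omega$ and $(c+\pi)\partial\ge z\partial$.
\item Let $c_q\in\Z^\Omega$ for $q\in Q$. Suppose that $q+c_q\partial\ge z$ for all $q$, and that $\det[c_q(q')]_{q,q'\in Q}=1$. Then there is a sequence of moves at vertices of $Q$ whose product $T$ satisfies $qT=c_q$ for all $q\in Q$.
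\end{enumerate}
\end{lemma}
\begin{proof}
For each $x\in\Z_+^\Omega$ there is a route from $z$, using only $z$ and $J$, whose chain $\pi$ satisfies $x\le\pi\partial\in\Z^\Omega$. To find it, fire $z$ many times and apply (M2) to the tokens in $J$. This proves (1).

For (2), we first make the following observation. Let $u\in Q$, and let $c\in\Z^\Omega$ satisfy $c(u)=0$. If $A_u\ge z$ and $A_u+c\partial\ge z$, then there is a move at $u$ with chain $c$. Indeed, write $c=c^+-c^-$ with disjoint supports, and take the route $\pi$ for $x=c^++c^-$. From $A_u$, run $\pi$ and then fire $c^+$. From $A_u+c\partial$, run $\pi$ and then fire $c^-$. The two routes end at the same vector, and neither uses $u$.

Now write $[c_q(q')]$ as a product of elementary matrices. Consider the operation which adds $\pm$ row $u'$ to row $u$. Apply (1) to $u\pm u'$. By the observation there is a move at $u$ with chain $\pm u'+\pi$, and the hypotheses of the lemma still hold after it. In this way we obtain a product $T$ with $qT\in\Z^\Omega$ and $(qT)|_Q=c_q|_Q$. The differences $c_q-qT$ vanish on $Q$, and the rows outside $Q$ have not changed. One more application of the observation at each $q$ finishes the proof.
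\end{proof}

\section{Matching rows}
\begin{definition}
Admissible matrices $A,B$ on $V$ are \emph{matched along} a finite set $S\subset V$ if the following conditions hold.
\begin{itemize}
\item[(P1)] They have the same relation $\equiv$, and each class has either no core for both, or cores of the same type.
\item[(P2)] Every nonzero element of the monoid is $[v]$ for infinitely many vertices $v$ that are sources of both matrices.
\item[(P3)] $A_s=B_s$ for all $s\in S$.
\item[(P4)] Each class $\gamma$ with infinite core has a comparison fixing every $s\in S\cap\gamma$.
\item[(P5)] For each class $\gamma$ with finite core, either $S$ contains the core of $B$, or $S\cap\gamma=\emptyset$ and $\gamma$ has an oriented comparison.
\end{itemize}
\end{definition}

In the first alternative of (P5), the two cores coincide by (P3). So the definition is symmetric in $A$ and $B$. Conditions (P1) and (P2) survive any finite sequence of moves. Our aim is to enlarge $S$, and we treat the three types of core in turn. In the next three lemmas, $A$ and $B$ are matched along $S$.

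\begin{lemma}\label{lem:inf}
Let $\gamma$ have infinite core, and let $v\in\gamma\setminus S$. After finitely many moves on $A$ in $\gamma\setminus S$, the matrices are matched along $S\cup\{v\}$.
\end{lemma}
\begin{proof}
Let $U$ be the comparison from (P4). Moves outside $S$ preserve the property that $U$ fixes $S\cap\gamma$. The core of $B$ is infinite, so $B$ has a path $v,s_1,\dots,s_k,q_0$ in $\gamma$ with $k\ge0$, $s_i\in S$ and $q_0\notin S\cup\{v\}$.

Choose $z$ in the core of $A$ outside $S\cup\{v,q_0\}\cup\supp vU$. Choose a finite set $W\subset\gamma\setminus\{z\}$ containing $v$, $q_0$ and $\supp vU$, such that each vertex of $W$ leads to $z$ in $A$ through $W$. Put $Q=W\setminus S$. For each $q\in Q$ in turn, fire along a shortest such path from $q$, so that $A_q\ge z$. These moves use only $W$. Hence $vU$ is still supported in $W$, and $z$ is still in the core.

Choose $c\in\Z^{H_\gamma}$ with $c|_\gamma=vU$ and $c\partial_A=v\partial_B$. The map $U$ induces an automorphism of $\Z^\gamma/\Z^{S\cap\gamma}$, so $c|_Q$ is a primitive vector. Apply Lemma \ref{lem:make}, with a source $t\notin S\cup W$. It makes $z$ a reservoir whose range contains $Q$, $\supp c$ and the supports of all $q\partial$, $q\in Q$. Since $c(z)=c(t)=0$, neither $vU$ nor $c\partial_A$ changes.

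As $|Q|\ge2$, there is a matrix in $SL(\Z^Q)$ whose row $v$ is $c|_Q$. Correct its other rows by Lemma \ref{lem:SL}(1), and apply Lemma \ref{lem:SL}(2) with $c_v=c+z$. We obtain
\[
A_v=B_v+z\partial,\qquad A_{q_0}\ge z .
\]
Starting from $B_v$, fire $s_1,\dots,s_k,q_0,z$ and then unfire $q_0,s_k,\dots,s_1$. This route has chain $z$ and does not use $v$. Its reverse is a move which makes $A_v=B_v$. The moves made since the construction of the reservoir have product $T$ with $vT=c$. So the new comparison $UT_\gamma^{-1}$ fixes $v$.
\end{proof}

\begin{lemma}\label{lem:fin}
Let $\gamma$ have finite noncyclic core, with $S\cap\gamma=\emptyset$. After finitely many moves in $\gamma$ on both matrices, they have the same core and the same rows on it.
\end{lemma}
\begin{proof}
Say that a matrix is \emph{full on} $Q\subset\gamma$ if every $q\in Q$ is a reservoir with range $\Omega=Q\cup H_\gamma^-$. Its core is then $Q$. We first make both matrices full on a common set.

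Apply Lemma \ref{lem:make}(1) to each matrix. Choose a finite set $Q\subset\gamma$ containing both cores, with $|Q|\ge3$. Consider $A$. In each row $q\in Q$ outside the core, fire the tokens in $\gamma$ until all of them lie in the core. Now $Q$ is closed. Apply Lemma \ref{lem:make}(2), where $W$ consists of $Q$ and the ends of the edges leaving the core. By Lemma \ref{lem:core}, we obtain a reservoir $z$ with range $\Omega$. In each other row $q\in Q$, fire along a shortest path to $z$ and then fire $z$ twice. Then $q\partial\ge z\partial$, so $A$ is full on $Q$. We treat $B$ in the same way.

By \eqref{eq:det}, the comparison has $\det U_Q=1$. Fix distinct $z,z'\in Q$. The primitive vectors $z$ and $zU$ lie in a direct summand of $\Z^Q$ of rank two. Choose $y\in\Z^Q$ which is primitive modulo this summand. Then $y$ is primitive modulo $z$, and $zU$ is primitive modulo $y+nz$ for every $n\in\Z$. We now apply Lemma \ref{lem:SL} to $A$ three times. Rows which are not prescribed are supplied by part (1), so $A$ remains full on $Q$.

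First use the reservoir $z$ and the set $Q\setminus\{z\}$. Take a matrix of determinant one whose row $z'$ is $y|_{Q\setminus\{z\}}$. The resulting product $T$ has $z'T_\gamma=y+nz$ for some $n$. So for the new comparison $U$, the vector $zU$ is primitive modulo $z'$.

Next use the reservoir $z'$ and the set $Q\setminus\{z'\}$. Take $c_z\in\Z^\Omega$ with $c_z|_\gamma=zU$ and $c_z\partial_A=z\partial_B$, and complete it to a matrix of determinant one. This is allowed because $B_z\ge z'$. Afterwards $A_z=B_z$ and $zU=z$.

Finally use the reservoir $z$ and the set $Q\setminus\{z\}$ again. Take $c_q\in\Z^\Omega$ with $c_q|_\gamma=qU$ and $c_q\partial_A=q\partial_B$. The required determinant is $\det U_Q=1$, and $B_q\ge z$. We obtain $A_q=B_q$ for all $q\in Q$.
\end{proof}

\begin{lemma}\label{lem:cyc}
The conclusion of Lemma \ref{lem:fin} also holds when the core is cyclic.
\end{lemma}
\begin{proof}
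By firing around the cycles, we arrange that the cores are loops:
\[
A_u=u+\xi,\qquad B_v=v+\eta .
\]
Here $H(\xi)=H(\eta)=H_\gamma^-$ by Lemma \ref{lem:core}. If $u\ne v$, we will carry the loop of $A$ from $u$ to $v$.

Suppose that $A_t=t+\xi$ with $t\in\gamma$, and that $t'\ne t$ is a vertex with $t'\equiv t+w$, where $[w]\le[\xi]$. By \eqref{eq:easy}, a move makes $A_{t'}=t+w$. Write $\xi\equiv w+\xi'$. A move at $t$ gives $A_t=t+w+\xi'$, and unfiring $t'$ gives $A_t=t'+\xi'$. Firing $t$ in the row of $t'$ gives $t'+\xi'+w$, and a further move gives $A_{t'}=t'+\xi$. So the loop has passed from $t$ to $t'$.

By firing in $A$ we have $v\equiv mu+\zeta$, with $m\ge1$ and $\zeta$ supported in $H_\gamma^-$. Both $u$ and $v$ generate the group $k_0$ of the core, which is $\Z$. Hence $m=1$. After further firing, $\zeta=w_1+\dots+w_k$ with each vertex $w_i$ reachable from $\xi$, so that $[w_i]\le[\xi]$. If $\zeta=0$, take $k=1$ and $w_1=0$. By (P2) there are distinct vertices $u=t_0,t_1,\dots,t_k=v$ with $t_i\equiv t_{i-1}+w_i$. We carry the loop along them.

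Now $A_v=v+\xi$. By \eqref{eq:det} with $Q=\{v\}$ we have $vU=v$, so $\eta-\xi\in\Z^{H_\gamma^-}\partial$. By \eqref{eq:sep}, there is a route from $\xi$ to $\eta$ within $H_\gamma^-$. It gives a move with $A_v=B_v$.
\end{proof}

We can now enlarge $S$ while changing only one of the matrices.

\begin{proposition}\label{prop:match}
Let $A,B$ be matched along $S$, and let $v\in V$. After finitely many moves on $A$ outside $S$, the matrices are matched along a finite set containing $S\cup\{v\}$.
\end{proposition}
\begin{proof}
We may assume that $v\notin S$. All moves will be made in the class $\gamma$ of $v$, so the conditions for the other classes persist. If $\gamma$ has no core, or its core is contained in $S$, use Lemma \ref{lem:transient}. If the core is infinite, use Lemma \ref{lem:inf}.

In the remaining case the core is finite and $S\cap\gamma=\emptyset$. Lemmas \ref{lem:fin} and \ref{lem:cyc} give matrices $A',B'$ which agree on a common core $Q$. Let $W\subset\gamma$ be a finite set containing $Q$, $v$ and the core of $B$. We also put into $W$ every vertex of $\gamma$ whose row was changed, or which was used, in the moves from $B$ to $B'$. By repeated use of Lemma \ref{lem:transient}, further moves on $A'$ make it agree with $B'$ on $W$.

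Now undo the moves from $B$ to $B'$, in reverse order. Each of them is made at some $q\in W$, by a route using only $W\setminus\{q\}$ and $H_\gamma^-$. The same change of row $q$ is a move on the other matrix too. Indeed, the rows in $W$ agree, and a firing of $w\in H_\gamma^-$ can be replaced by a route from $w$ to $B_w$ within $H_\gamma^-$. We end with a matrix which is obtained from $A$ by moves in $\gamma$ and is matched with $B$ along $S\cup W$.
\end{proof}

\section{Classification of graph pairs}
\begin{proposition}\label{prop:limit}
If $A$ and $B$ are matched along the empty set, there is an isomorphism $(C^*(A),\D(A))\to(C^*(B),\D(B))$ sending $p_v$ to $p_v$ for all $v$.
\end{proposition}
\begin{proof}
Enumerate the countable sets $V$, $L(A)$, $\Delta(A)$, $L(B)$ and $\Delta(B)$. We construct matrices $A^{(n)},B^{(n)}$, matched along increasing finite sets $S_n$, by moves outside the set already matched. By Lemma \ref{lem:iso}, we regard the generators of $C^*(A^{(n)})$ as elements of $C^*(A)$, and likewise for $B$.

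At stage $n$, write the $n$th element of $L(A)$ as a $*$-polynomial in the current generators. Write the $n$th element of $\Delta(A)$ as a combination of the current projections $s_\alpha s_\alpha^*$. Only finitely many rows are involved. By Proposition \ref{prop:match}, moves on the $B$-side alone add these rows, and the $n$th vertex, to the matched set. Then do the same with the two sides exchanged.

Each row is eventually constant, with the same value on both sides. Let $C$ be the resulting admissible matrix. The generators belonging to each row are also eventually constant. They form a Cuntz--Krieger $C$-family, and so define a homomorphism $\psi\colon C^*(C)\to C^*(A)$. By construction, the image of $\psi$ contains $L(A)$, and $\psi(\Delta(C))=\Delta(A)$.

Let $E_n$ be the finite graph formed by the edges of $C$ starting in $S_n$ and their endpoints. By the gauge-invariant uniqueness theorem \cite{Rae}, the algebra $C^*(E_n)$ embeds in both $C^*(C)$ and $C^*(A^{(n)})=C^*(A)$. So $\psi$ is isometric on a dense union of subalgebras, and is an isomorphism of pairs. The same argument applies to $B$.
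\end{proof}

\begin{theorem}\label{thm:main}
For countable graphs $E$ and $F$, the following assertions are equivalent:
\begin{enumerate}
\item $(C^*(E),\D(E))$ and $(C^*(F),\D(F))$ are relatively Morita equivalent.
\item $(C^*(E)\otimes\K,\D(E)\otimes\C)\cong(C^*(F)\otimes\K,\D(F)\otimes\C)$.
\item $G_E\times\R\cong G_F\times\R$.
\item There is an oriented isomorphism $(\mu,\nu)\colon\Inv(E)\to\Inv(F)$.
\end{enumerate}
Given $(\mu,\nu)$ as in \textup{(4)}, the isomorphism in \textup{(2)} can be chosen to induce $\mu$. If $E$ and $F$ have finitely many vertices, their graph pairs are isomorphic if and only if \textup{(4)} holds with $\mu[1]=[1]$.
\end{theorem}
\begin{proof}
The vertex projections form an orthogonal approximate unit, so graph pairs are relative $\sigma$-unital in the sense of \cite{Ma}. Thus (1)$\Leftrightarrow$(2) is \cite[Theorem 1.1]{Ma}, and (2)$\Leftrightarrow$(3) is \cite[Theorem 4.2]{CRS}. If $Z$ is a full clopen set of units of a graph groupoid $G$, conjugation by an open bisection gives $G|_Z\times\R\cong G\times\R$ \cite[Proposition 2.5]{CRS}. This isomorphism preserves classes in the monoid. So we may pass to desingularizations $A$ and $B$, and (3)$\Rightarrow$(4) is Proposition \ref{prop:nec}.

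Assume (4), and identify $M_A$ with $M_B=:M$ by $\mu$. Put
\[
V=V_A\sqcup V_B\sqcup\bigl((M\setminus\{0\})\times\N\bigr).
\]
Each element of $V$ has an obvious label in $M$. Extend $A$ to a matrix $\hat A$ on $V$ by making each new vertex a source, whose row is a vector in $\Z_+^{V_A}$ representing its label. Extend $B$ to $\hat B$ in the same way. For both matrices, two vectors are equivalent exactly when their labels have the same sum. The components, index maps and signs have not changed. Thus (P1) and (P2) hold.

Let $\gamma$ be a class with cores $K$ and $K'$. The group $k_1(K')$ is the kernel of $I-\hat B_\gamma$, so it is a direct summand of $\Z^\gamma$. Define $U=\nu_K^{-1}$ on it. For each element $c$ of a basis of a complement, choose $c'\in\Z^{H_\gamma}$ with $c'\partial_{\hat A}=c\partial_{\hat B}$, and put $cU=c'|_\gamma$. Since $\nu_K$ respects the index maps, $U$ satisfies the congruence required of a comparison. In particular $I-\hat B_\gamma=U(I-\hat A_\gamma)$. These two matrices have the same image, and $U$ is bijective between their kernels. So $U$ is an automorphism. It is oriented when $K$ is finite.

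Hence $\hat A$ and $\hat B$ are matched along the empty set, and Proposition \ref{prop:limit} identifies their pairs. The pairs of $E$ and $F$ are the full corners of this pair cut by $P_E=\sum_{v\in E^0}p_v$ and $P_F=\sum_{v\in F^0}p_v$. By the first paragraph we obtain (2), with an isomorphism inducing $\mu$.

Suppose that the vertex sets are finite and $\mu[1]=[1]$. By (M1), we can write $P_E=\sum_is_{\alpha_i}s_{\alpha_i}^*$ and $P_F=\sum_is_{\beta_i}s_{\beta_i}^*$ with $r(\alpha_i)=r(\beta_i)$. Conjugation by $\sum_is_{\beta_i}s_{\alpha_i}^*$ is then an isomorphism of the two graph pairs. Conversely, an isomorphism of graph pairs gives $G_E\cong G_F$ by \cite[Theorem 5.1]{BCW}. The map $\mu$ constructed from it in Proposition \ref{prop:nec} preserves the class of the unit.
\end{proof}

\section{Graph pairs with infinite components}
A graph satisfies Condition (K) exactly when it has no cyclic component. In that case its invariant depends only on the $C^*$-algebra.

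\begin{lemma}\label{lem:Cstar}
If $E$ and $F$ satisfy Condition \textup{(K)}, every isomorphism $C^*(E)\otimes\K\to C^*(F)\otimes\K$ induces an isomorphism $\Inv(E)\to\Inv(F)$.
\end{lemma}
\begin{proof}
We pass to desingularizations. The map $\mu$ is given by (M4). The ideals are the ideals $I_H$ generated by saturated hereditary sets, and $K_0(I_H)=k_0(H)$. The sets $H_K$ are those $H$ for which $I_H$ has a largest proper ideal with purely infinite quotient. This quotient is Morita equivalent to $C^*(A_K)$. Its $K_1$-group is $k_1(K)$, and by \cite{CET} its index map is $\delta_K$, up to a fixed sign convention.
\end{proof}

\begin{theorem}\label{thm:rigid}
Suppose that all components of $E$ and $F$ are infinite. Their graph pairs are relatively Morita equivalent if and only if $C^*(E)\otimes\K\cong C^*(F)\otimes\K$. If both graphs have finitely many vertices, the graph pairs are isomorphic if and only if $C^*(E)\cong C^*(F)$.
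\end{theorem}
\begin{proof}
Every isomorphism of the invariants is oriented. Apply Lemma \ref{lem:Cstar} and Theorem \ref{thm:main}.
\end{proof}

\begin{theorem}\label{thm:simple}
Let $C^*(E)$ and $C^*(F)$ be purely infinite simple, and suppose that in each graph infinitely many edges lie on cycles. The graph pairs are relatively Morita equivalent if and only if $K_i(C^*(E))\cong K_i(C^*(F))$ for $i=0,1$. They are isomorphic if and only if, in addition, either both algebras are nonunital, or both are unital and the isomorphism of $K_0$-groups can be chosen to preserve $[1]$.
\end{theorem}
\begin{proof}
The monoid is $\{0\}\sqcup K_0$. There is one component $K$, and it is infinite. We have $H_K^-=\emptyset$ and $k_1(K)=K_1$. So Theorem \ref{thm:main} gives everything except the isomorphism in the nonunital case.

In that case $G_E$ and $G_F$ are reductions of one graph groupoid to two noncompact open sets. By (M1), every nonempty compact open set contains a nonempty compact open subset of any given class in $K_0$. So each of the two open sets is a disjoint union of a sequence of nonempty compact open sets of class $0$. By (M1) again, any two sets of this kind are joined by a compact open bisection. The union of such bisections conjugates $G_E$ onto $G_F$.
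\end{proof}

\begin{corollary}\label{cor:ER}
There is a diagonal-preserving isomorphism $\mathcal{O}_\infty\cong\mathcal{O}_{\infty,-}$. Hence isomorphism of unital graph pairs is not generated by the unital flow moves of \cite{ER1}.
\end{corollary}
\begin{proof}
The algebras are isomorphic, and each graph has finitely many vertices and one infinite component. So Theorem \ref{thm:rigid} applies. Eilers--Ruiz have shown that the two graphs are not related by those moves; see \cite{ER1} and the introduction of \cite{ER2}.
\end{proof}

\begin{remark}
An isomorphism of graph pairs gives an isomorphism of graph groupoids \cite{BCW}. So in Theorems \ref{thm:rigid} and \ref{thm:simple} it also gives isomorphisms of the topological full groups, and of the Leavitt path algebras over every commutative unital ring.

For $E$ as in Theorem \ref{thm:simple}, Theorem \ref{thm:main} lifts every automorphism of $K_0(C^*(E))$ to the stabilized pair. Thus the relative Picard group of \cite{Ma} maps onto $\operatorname{Aut}(K_0(C^*(E)))$. This extends the surjectivity in \cite[Theorem 1.3]{Ma} to infinite graphs.
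\end{remark}

\section{Graph $C^*$-algebras of real rank zero}
Without the diagonal, we can make every finite noncyclic component infinite. The gluing argument below is modelled on the proof of the invariance of the Cuntz splice by Eilers--Restorff--Ruiz--S{\o}rensen \cite{ERRS1}. We need \cite[Theorem 4.5]{ET}: graph $C^*$-algebras with exactly one nontrivial ideal are classified up to stable isomorphism by their six-term exact sequences, together with the order on the $K_0$-groups.

\begin{lemma}\label{lem:splice}
If an admissible matrix $A$ has no cyclic component, then $C^*(A)$ is stably isomorphic to the $C^*$-algebra of an admissible matrix whose components are all infinite.
\end{lemma}
\begin{proof}
For $n\in\{2,\infty\}$, let $\Sigma_n$ be the graph with vertices $g_i,h_i$ for positive integers $i\le n$. It has a loop at each vertex, and a pair of opposite edges between $g_i$ and $h_i$ and between $g_i$ and $g_{i+1}$. The matrix $\Sigma_n-I$ sends $h_i$ to $g_i$ and $g_i$ to $h_i+g_{i-1}+g_{i+1}$, where missing terms are omitted. So it is bijective, and $\det(I-\Sigma_2)=1$.

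Choose a vertex $u$ in each finite component of $A$. Attach to each such $u$ its own copy of $\Sigma_n$, by edges $e\colon u\to g_1$ and $f\colon g_1\to u$. Call the result $A^{[n]}$. All components of $A^{[\infty]}$ are infinite.

\emph{Step 1: $C^*(A)$ and $C^*(A^{[2]})$ are stably isomorphic.}
The saturated hereditary sets and the components of the two matrices correspond. Define a map from the two-term complex $\partial_A$ to the complex $\partial_{A^{[2]}}$ as follows. It is the inclusion on the target. On the domain it sends each chosen $u$ to $u-h_1$ and fixes the other vertices. On each saturated hereditary set and each component, the quotient complex is a sum of copies of $\Sigma_2-I$. So we obtain isomorphisms of all the groups $k_0$ and $k_1$, compatible with the index maps.

By \eqref{eq:sep}, the rule $[x]\mapsto[x]$ is a well-defined injection of monoids. In $k_0(H(u))$ we have $g_1=g_2=h_2=0$ and $h_1=-u$. There is a forward route in $A$ from $u$ to some $2u+\xi$. Then $u+\xi$ represents $0$ and $u+2\xi$ represents $-u$, and both generate $H(u)$. By \eqref{eq:sep}, the injection is onto. Subtracting row $h_1$ from row $u$ makes the matrix $I-A^{[2]}$ of the enlarged component block triangular, with blocks $I-A_K$ and $I-\Sigma_2$. So signs are preserved, by (S1) and (S2), and Theorem \ref{thm:main} applies.

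\emph{Step 2: $C^*(A^{[2]})$ and $C^*(A^{[\infty]})$ are stably isomorphic.}
Let $T_n$ be $\Sigma_n$ with an added sink $q$ and an edge $f\colon g_1\to q$. The only nontrivial ideal of $C^*(T_n)$ is the copy of $\K$ generated by $p_q$. The quotient is purely infinite simple with zero $K$-theory. By \cite{ET} there is an isomorphism
\[
\theta\colon C^*(T_\infty)\otimes\K\longrightarrow C^*(T_2)\otimes\K .
\]
In both algebras $p_q$ is a minimal projection of the ideal, and $p_{g_1}$ is full with class $0$ in $K_0$. By (M3) and (M4), which also hold for graphs with sinks, $\theta$ preserves the equivalence classes of these two orthogonal projections. After conjugating by a unitary multiplier, we may assume that $\theta$ fixes $p_q\otimes e_{11}$ and $p_{g_1}\otimes e_{11}$.

For each chosen $u$ there is an embedding $\iota_u\colon C^*(T_2)\to C^*(A^{[2]})$ with $\iota_u(p_q)=p_u$. We define a Cuntz--Krieger $A^{[\infty]}$-family in $C^*(A^{[2]})\otimes\K$. For a vertex or edge of $A$, or an edge $e$, take the generator $x\otimes e_{11}$. For a vertex or edge of the copy of $\Sigma_\infty$ at $u$, or its edge $f$, take $(\iota_u\otimes\mathrm{id})\theta(x\otimes e_{11})$. The relations hold because $\theta$ fixes the two projections. By the Cuntz--Krieger uniqueness theorem \cite{Rae}, we obtain an embedding of $C^*(A^{[\infty]})$.

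Let $P$ be the sum of the projections $p_v$ over the vertices of $A$. The corner $PC^*(A^{[2]})P$ is spanned by the elements $s_\alpha s_\beta^*$ with $\alpha,\beta$ starting in $A$. Cut these paths at the edges $e$ and after the edges $f$. This writes $s_\alpha s_\beta^*$ as a product of generators of $A$, elements $s_e$, their adjoints, and elements of the corners $\iota_u\bigl((p_q+p_{g_1})C^*(T_2)(p_q+p_{g_1})\bigr)$. After tensoring with $e_{11}$, each factor lies in the image of the embedding. Hence
\[
PC^*(A^{[\infty]})P\cong PC^*(A^{[2]})P .
\]
Both corners are full, so the algebras are stably isomorphic \cite{Br}.
\end{proof}

\begin{theorem}\label{thm:rr0}
Let $E$ and $F$ be countable graphs satisfying Condition \textup{(K)}. Then $C^*(E)\otimes\K\cong C^*(F)\otimes\K$ if and only if $\Inv(E)\cong\Inv(F)$.
\end{theorem}
\begin{proof}
Necessity is Lemma \ref{lem:Cstar}. For sufficiency, Lemmas \ref{lem:splice} and \ref{lem:Cstar} reduce us to the case in which all components are infinite. Then every isomorphism of invariants is oriented, and Theorem \ref{thm:main} applies.
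\end{proof}

An isomorphism of \emph{ordered filtered $K$-theory} consists of an isomorphism of ideal lattices and isomorphisms of the $K$-groups of corresponding subquotients. These are required to preserve the order on $K_0$ and to commute with the six-term sequences.

\begin{corollary}\label{cor:ERR}
Two graph $C^*$-algebras of countable graphs, each with finitely many ideals, are stably isomorphic if and only if their ordered filtered $K$-theories are isomorphic.
\end{corollary}
\begin{proof}
Necessity is clear. Both graphs satisfy Condition (K), and we may take them to be admissible. Let $H\mapsto H'$ and $\phi_H\colon k_0(H)\to k_0(H')$ come from an isomorphism of ordered filtered $K$-theory. Let $x\ge0$ with $H(x)=H$, and represent $\phi_H[x]$ by a vector $y\in\Z_+^{H'}$.

Let $J'$ be a maximal proper saturated hereditary subset of $H'$. The simple quotient $I_{H'}/I_{J'}$ is AF or purely infinite. The order on $K_0$ distinguishes these cases, so $I_H/I_J$ is of the same kind. In the AF case, $x$ has nonzero image in $K_0(I_H/I_J)$, so $y$ is not supported in $J'$. In the other case, some $u\in H'\setminus J'$ has a forward route to a vector $2u+\xi$. We then add $u+\xi$ to $y$, which does not change its class in $k_0(H')$.

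After doing this for all $J'$ we have $H(y)=H'$. By \eqref{eq:sep}, the rule $\mu[x]=[y]$ defines a monoid homomorphism, and by symmetry it is an isomorphism. It induces the maps $\phi_H$. Together with the given isomorphisms of $K_1$-groups, it is an isomorphism of invariants. Theorem \ref{thm:rr0} finishes the proof.
\end{proof}

\begin{remark}
Cyclic components are allowed in Theorem \ref{thm:main}. We do not classify the algebras without their diagonals when cyclic components are present; for unital algebras this is done in \cite{ERRS2}.
\end{remark}

\end{document}
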